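\documentclass[twoside,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{qu}[equation]{Question}
\newtheorem{rem}[equation]{Remark}

\newcommand{\ind}{\operatorname{\mathsf{ind}}}
\renewcommand{\exp}{\operatorname{\mathsf{exp}}}
\newcommand{\Br}{\operatorname{\mathsf{Br}}}
\newcommand{\ch}{\operatorname{\mathsf{ch}}}
\newcommand{\Aut}{\operatorname{\mathsf{Aut}}}
\newcommand{\su}{\widehat{u}}
\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\mfm}{\mathfrak{m}}
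\newcommand{\mc}{\mathcal}
\newcommand{\ee}{\mathrm{e}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}
\title[Failure of descent for the $C_2$-property]{Failure of descent for the $C_2$-property and the strong $u$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a prime number $p$ and $k\in\nat$, a cyclic extension $L/F$ of degree $p^k$ of nonreal fields is constructed such that $L$ is a $C_2$-field while $F$ carries a division algebra of exponent $p$ and index $p^{k+1}$.
As a consequence, for every $i\geq 2$, the $C_i$-property does not descend along finite extensions of nonreal fields.
Moreover, the strong $u$-invariant can drop in a finite extension from arbitrarily large values to $4$, which answers a question of Becher, Daans and Mehmeti.

\medskip\noindent
{\sc Classification} (MSC 2020): 11E76, 11E81, 14C35, 16K50, 55N22
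\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field and $i$ a natural number.
One calls $F$ a \emph{$C_i$-field} if, for all $d\geq 1$, every form of degree $d$ over $F$ in more than $d^i$ variables has a nontrivial zero.
If $F$ is nonreal and of characteristic different from $2$, then its \emph{$u$-invariant} $u(F)$ is the supremum of the dimensions of the anisotropic quadratic forms over $F$, and its \emph{strong $u$-invariant} is
$$\su(F)\,=\,\tfrac12\sup\{u(E)\mid E/F\text{ finitely generated of transcendence degree }1\}\,.$$
The latter goes back to \cite{HHK09}, where it serves to compute $u$-invariants of function fields over complete discretely valued fields.
Since $u(F(X))\geq 2u(F)$, we have $u(F)\leq\su(F)$.
Background on $C_i$-fields and on the $u$-invariant can be found in \cite{Pfi95}.

We write $\Br(F)$ for the Brauer group of $F$.
For $\alpha\in\Br(F)$, the index and the exponent of $\alpha$ are denoted by $\ind\alpha$ and $\exp\alpha$, and its image over an extension field $E$ by $\alpha_E$.
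Throughout, $p$ is a prime number.

\begin{thm}[Tsen, Lang, Nagata]\label{T:TLN}
Let $F$ be a $C_i$-field and $E/F$ a field extension of finite transcendence degree $n$. Then $E$ is a $C_{i+n}$-field.
\end{thm}
\begin{proof}
See \cite[Chapter 5, Section 1]{Pfi95}.
\end{proof}

In particular, a $C_i$-field $F$ of characteristic different from $2$ satisfies $\su(F)\leq 2^i$, and its finite extensions are again $C_i$-fields.
Likewise, it is clear from the definition that $\su(L)\leq\su(F)$ for every finite extension $L/F$.
Our topic is the opposite direction.
The following was asked by Becher, Daans and Mehmeti in \cite[Question 5.6]{BDM25}.

\begin{qu}\label{Q:su}
Is $\su(L)=\su(F)$ for every finite field extension $L/F$?
\end{qu}

They prove equality for normal extensions of odd degree \cite[Proposition 5.5]{BDM25}.
The analogous problem for the $C_i$-property needs the assumption that $F$ is nonreal, as the extension $\cc/\mathbb{R}$ shows.

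\begin{qu}\label{Q:Ci}
Let $F$ be a nonreal field having a finite extension which is a $C_i$-field. Is $F$ a $C_i$-field?
\end{qu}

The case where $F$ has transcendence degree $i$ over a real closed field is a conjecture of Lang \cite{Lan53}.
For $i=2$, its predictions on quadratic forms and on the index of Brauer classes were confirmed by Benoist \cite{Ben19} for real algebraic surfaces.
Furthermore, the cohomological dimension of a nonreal field does not change in finite extensions, by a theorem of Serre \cite{Ser65}.
Hence it cannot be used to produce a counterexample.
We will instead use the index of Brauer classes, which is restricted over $C_2$-fields in the following way.

\begin{thm}[Artin]\label{T:Artin}
Let $F$ be a $C_2$-field and $\alpha\in\Br(F)$. If $\exp\alpha$ is a power of $2$ or of $3$, then $\ind\alpha=\exp\alpha$.
\end{thm}
\begin{proof}
See \cite[Appendix]{Art82}.
\end{proof}

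Merkurjev \cite{Mer91} constructed fields of any even $u$-invariant by towers of function fields of quadrics over which a given algebra keeps its index.
The behaviour of $u$ in algebraic extensions was studied by this method in \cite{LeM94} and \cite{MW95}, and we claim no novelty for the fact that $u$ itself can change.
A variant of the method is due to Becher and Bing\"ol \cite[Section 4]{BB23}.
They steer the tower by lower bounds on the indices of a Brauer class and its multiples.
This gives a quadratic extension with a Brauer class of exponent $2$ on the larger field whose index would be impossible on the smaller one, so that $u$ rises from $4$ to $6$.
Our examples resemble theirs, with the roles of the two fields exchanged.
The difficulty is that, in order to control $\su(L)$ or the $C_2$-property of $L$, it does not suffice to treat one smooth quadric at a time.
We have to give points to hypersurfaces of any degree and with arbitrary singularities, and no index reduction formula is available for these.

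In Section~\ref{S:genus}, we show that every hypersurface occurring in the $C_2$-condition receives a morphism from a smooth projective variety on which a certain genus takes a unit value.
The use of cobordism classes supported on a singular divisor is inspired by \cite{ELW15}, and the condition on the genus is a form of isotropy for the second Morava $K$-theory in the sense of Vishik \cite{Vis24}.
For an earlier application of towers of function fields to the $C_i$-conditions, see \cite{CTM04}.

In Section~\ref{S:index}, we prove that such a variety carries a vector bundle which behaves modulo $p$ like a rational point.
Under Weil restriction along an extension of degree $p^k$, this improves to a congruence modulo $p^{k+1}$.
We deduce in Theorem~\ref{T:index} that division algebras of degree $p^{k+1}$ remain division algebras over the function field of the Weil restriction.

Section~\ref{S:examples} contains the construction of the fields; see Theorem~\ref{T:tower}.
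We obtain in Theorem~\ref{T:su} a cyclic extension $L/F$ of degree $2^k$ such that $L$ is a $C_2$-field and
$$\su(L)=4\qquad\text{and}\qquad\su(F)\geq 2k+4\,.$$
So the answer to Question~\ref{Q:su} is negative, and $\su(F)$ cannot even be bounded in terms of $\su(L)$ alone.
The answer to Question~\ref{Q:Ci} is negative for every $i\geq 2$, already for quadratic extensions; see Corollary~\ref{C:Ci}.
Our method does not decide the case $i=1$.

\section{Hypersurfaces and a genus of height $2$}\label{S:genus}

Formal group laws are understood to be one-dimensional and commutative.
The following auxiliary data will be kept fixed until the end of Section~\ref{S:index}.

\begin{lem}\label{L:fgl}
There exist a field $\Lambda$ of characteristic $p$, a valuation ring $A$ of $\Lambda$ with maximal ideal $\mfm$, a formal group law $\Phi$ over $A$ and a power series $\varphi(T)=\sum_{j\geq1}\beta_jT^j$ over $\Lambda$ with the following properties:
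\begin{enumerate}[$(i)$]
\item The reduction of $\Phi$ modulo $\mfm$ has height $2$.
\item $\beta_1\neq0$ and $\varphi(\Phi(S,T))=\varphi(S)+\varphi(T)-\varphi(S)\varphi(T)$.
\item $\beta_j\in\mfm$ for all $j\geq 1$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Proposition 1.1]{LT66}, there is a formal group law $\Phi$ over $\ff_p[\![\epsilon]\!]$ which has height $2$ modulo $\epsilon$ and height $1$ over $\ff_p(\!(\epsilon)\!)$.
Let $\Lambda$ be an algebraic closure of $\ff_p(\!(\epsilon)\!)$ and $A$ its valuation ring. Then $(i)$ holds.
Over $\Lambda$, any two formal group laws of height $1$ are isomorphic \cite{Laz55}.
We take for $\varphi$ an isomorphism from $\Phi$ to the multiplicative law $S+T-ST$, so that $(ii)$ holds.

Since $A$ has characteristic $p$, multiplication by $p$ in $\Phi$ is given by $g(T^p)$ for some $g\in TA[\![T]\!]$.
By $(i)$, the linear coefficient $g_1$ of $g$ lies in $\mfm$.
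Multiplication by $p$ in the multiplicative law is given by $T^p$.
Thus $\varphi(g(T^p))=\varphi(T)^p$, which means that
$$\sum_{j\geq 1}\beta_j\,g(T)^j=\sum_{j\geq1}\beta_j^p\,T^j\,.$$
Let $n\geq 1$ be such that $\beta_1,\dots,\beta_{n-1}\in\mfm$.
Comparing the coefficients of $T^n$ gives $\beta_n^p-g_1^n\beta_n\in\mfm$.
If we had $\beta_n\notin\mfm$, then $\beta_n^{-1}\in A$, and multiplication by $\beta_n^{-p}$ would give $1-g_1^n\beta_n^{1-p}\in\mfm$.
This is impossible, as $g_1\in\mfm$.
Hence $(iii)$ follows by induction.
\end{proof}

Apart from $\Lambda$, the field $\cc$ and the power series fields in Corollary~\ref{C:Ci}, all fields considered from here on are countable and of characteristic $0$.
In particular, they can be embedded into $\cc$.
Varieties are assumed to be connected, but not necessarily geometrically connected.

Let $\Laz$ be the Lazard ring, that is, the coefficient ring of the universal formal group law.
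We identify it with the complex cobordism ring by Quillen's theorem \cite{Qui69}.
Let $\Omega_*$ denote algebraic cobordism.

\begin{thm}[Levine--Morel]\label{T:LM}
Let $K$ be a field.
\begin{enumerate}[$(a)$]
\item The homomorphism $\Laz\to\Omega_*(K)$ which classifies the formal group law of $\Omega_*$ is an isomorphism.
For any embedding $K\to\cc$, it identifies the class $[Z]$ of a smooth projective $K$-variety $Z$ with the cobordism class of the manifold $Z(\cc)$.
\item Let $P$ be a smooth projective $K$-variety and $X\subseteq P$ a closed subset.
Every element of $\Omega_*(P)$ that vanishes on $P\setminus X$ is a $\zz$-linear combination of classes of morphisms $Z\to P$ with image in $X$, where $Z$ is a smooth projective $K$-variety.
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Theorem 4.3.7 and Example 1.2.10]{LM07} for $(a)$, and \cite[Theorem 3.2.7 and Lemma 2.5.11]{LM07} for $(b)$.
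\end{proof}

Let $\gamma:\Laz\to A$ be the ring homomorphism which classifies $\Phi$.
We say that a smooth projective variety $Z$ has \emph{unit genus} if $\gamma([Z])\in A^\times$.

A field is called \emph{$p$-special} if the degrees of all its finite extensions are powers of $p$.

\begin{prop}\label{P:hypersurface}
Let $K$ be a $p$-special field, $d\geq 1$, and $f$ a form of degree $d$ over $K$ in more than $d^2$ variables.
Then there exists a geometrically connected smooth projective $K$-variety $Z$ of unit genus with a morphism to the projective zero locus of $f$.
\end{prop}
\begin{proof}
Let $p^v$ be the largest power of $p$ dividing $d$, and set $q=p^{2v}$.
As $q\leq d^2$, we may set some variables equal to zero and assume that $f$ is a form in $q+1$ variables.
Let $X\subseteq\pp^q_K$ be its zero locus.

Let $\sum_{j\geq 1}a_jT^j\in\Laz[\![T]\!]$ be the multiplication by $d$ in the universal formal group law.
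Since $\Phi$ has height $2$ modulo $\mfm$, we have $\gamma(a_j)\in\mfm$ for $j<q$ and $\gamma(a_q)\in A^\times$.
In $\Omega_*(\pp^q_K)$, we consider the Chern classes $h=c_1(\mc O(1))$ and
$$\xi\,=\,c_1(\mc O(d))\,=\,\sum_{j=1}^q a_jh^j\,.$$
Here $h^j$ is the class of a linear subspace of codimension $j$.
Hence the push-forward of $\xi$ to $\Omega_*(K)=\Laz$ is $\sum_{j=1}^qa_j[\pp^{q-j}]$, and $\gamma$ maps it to a unit of $A$.

The line bundle $\mc O(d)$ is trivial on $\pp^q_K\setminus X$, so $\xi$ vanishes there.
By Theorem~\ref{T:LM}~$(b)$, it follows that $\sum_{j=1}^qa_j[\pp^{q-j}]$ is a $\zz$-linear combination of classes of smooth projective varieties mapping to $X$.
As $A$ is local, one of these varieties has unit genus. Call it $Z$.

Let $K'$ be the algebraic closure of $K$ in $K(Z)$.
The manifold $Z(\cc)$ has $[K':K]$ components. They are conjugate varieties and thus have the same Chern numbers.
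Hence $[Z]$ is divisible by $[K':K]$ in $\Laz$.
Since $A$ has characteristic $p$, the degree $[K':K]$ is prime to $p$.
Therefore $K'=K$, and $Z$ is geometrically connected.
\end{proof}

\section{The index over function fields of Weil restrictions}\label{S:index}

Let $M$ be a smooth projective $\cc$-variety of dimension $n$, and let $t_1,\dots,t_n$ be the Chern roots of its tangent bundle in rational cohomology.
We denote by $\mathsf K(M)$ the Grothendieck ring of topological complex vector bundles on $M(\cc)$, taken modulo torsion.
Every coherent sheaf on $M$ has a class in $\mathsf K(M)$.
For $y\in\mathsf K(M)$, we set
$$\chi(y)=\int_M\ch(y)\prod_{i=1}^n\frac{t_i}{1-\ee^{-t_i}}\,.$$
Let $\eta(T)=T+\dots\in(\Laz\otimes\qq)[\![T]\!]$ be the exponential of the universal formal group law.
We need three classical facts.

\begin{thm}\label{T:top}
With this notation, the following hold:
\begin{enumerate}[$(a)$]
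\item $\chi$ takes values in $\zz$, and it maps the class of a coherent sheaf to its Euler characteristic.
\item The pairing $\mathsf K(M)\times\mathsf K(M)\to\zz$, $(y,y')\mapsto\chi(yy')$ is unimodular.
\item Let $E$ be a topological complex vector bundle on $M(\cc)$ with Chern roots $w_1,\dots,w_r$. For $j\geq1$ there exists $s_j(E)\in\Laz$ such that, in $\Laz\otimes\qq$,
$$[M]=\int_M\prod_{i=1}^n\frac{t_i}{\eta(t_i)}\qquad\text{and}\qquad s_j(E)=\int_M\sum_{l=1}^r\eta(w_l)^j\prod_{i=1}^n\frac{t_i}{\eta(t_i)}\,.$$
\end{enumerate}
\end{thm}
\begin{proof}
Part $(a)$ is the Riemann--Roch theorem of Hirzebruch together with the integrality theorem of \cite{AH59}.
Part $(b)$ follows from Poincar\'e duality in complex $K$-theory \cite[Part III, Section 10]{Ada74} and the universal coefficient theorem for $K$-theory \cite{Yos75}.
In $(c)$, one takes for $s_j(E)$ the value on the fundamental class of the $j$-th power sum in the cobordism Chern roots of $E$.
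The formulae are then instances of the Riemann--Roch theorem for complex cobordism; see \cite{Buc70} or \cite[Part II]{Ada74}.
\end{proof}

Given a $K$-variety $Z$, a vector bundle $\mc V$ on $Z$ and an embedding $\tau:K\to\cc$, we write $Z_\tau$ and $\mc V_\tau$ for their base changes along $\tau$.
The proof of the next statement compares characteristic numbers in $K$-theory and in cobordism, in the spirit of the Hattori--Stong theorem.

\begin{prop}\label{P:bundle}
Let $K$ be a field and $Z$ a geometrically connected smooth projective $K$-variety of unit genus.
There exists a vector bundle $\mc V$ on $Z$ such that, for every embedding $\tau:K\to\cc$ and every closed point $z$ of $Z_\tau$, we have
$$[\mc V_\tau]-[\mc O_z]\,\in\, p\,\mathsf K(Z_\tau)\,.$$
\end{prop}
\begin{proof}
Let $n=\dim Z$.
We first lift the data of Lemma~\ref{L:fgl} to a torsion-free ring.
Let $R=\zz[b_1^{\pm1},b_2,b_3,\dots]$ with indeterminates $b_j$. Set $\psi(T)=\sum_{j\geq1}b_jT^j$, and let $\psi^{-1}\in R[\![T]\!]$ be its inverse under composition.
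Then
$$\Psi(S,T)=\psi^{-1}\big(\psi(S)+\psi(T)-\psi(S)\psi(T)\big)$$
is a formal group law over $R$. Let $\delta:\Laz\to R$ be the homomorphism classifying it.
Let $\rho:R\to\Lambda$ be the homomorphism with $\rho(b_j)=\beta_j$ for all $j$.
By Lemma~\ref{L:fgl}~$(ii)$, it maps $\Psi$ to $\Phi$, whereby $\rho\circ\delta=\gamma$.
We set
$$\varepsilon(T)=\psi^{-1}(1-\ee^{-T})\in(R\otimes\qq)[\![T]\!]\,.$$
The exponential of $\Psi$ is $\varepsilon(b_1T)$.

Next we define $\mc V$.
The series $\prod_{i=1}^nU_i/\psi^{-1}(U_i)\in R[\![U_1,\dots,U_n]\!]$ is symmetric.
We discard its terms of degree greater than $n$, substitute $U_i=1-V_i$, and write the result as a polynomial over $R$ in the elementary symmetric functions of $V_1,\dots,V_n$.
Replacing the $j$-th elementary symmetric function by the $j$-th exterior power of the cotangent bundle of $Z$, we obtain a finite sum $\sum_sr_s[\mc V_s]$ with $r_s\in R$ and vector bundles $\mc V_s$ on $Z$.
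By construction, on every $Z_\tau$ we have
\begin{equation}\label{E:theta}
\sum_sr_s\ch(\mc V_{s,\tau})=\prod_{i=1}^n\frac{1-\ee^{-t_i}}{\varepsilon(t_i)}\,.
\end{equation}
Since $\gamma([Z])\notin\mfm$, there is an $\ff_p$-linear map $\ell:\Lambda\to\ff_p$ with $\ell(\mfm)=0$ and $\ell(\gamma([Z]))=1$.
Let $m_s\in\{0,\dots,p-1\}$ represent $\ell(\rho(r_s))$, and set $\mc V=\bigoplus_s\mc V_s^{\oplus m_s}$.

Now fix $\tau$ and $z$.
Let $E$ be a topological complex vector bundle of rank $r$ on $Z_\tau(\cc)$, with Chern roots $w_1,\dots,w_r$.
As $\ee^{-T}=1-\psi(\varepsilon(T))$, the dual bundle $E^*$ satisfies
$$\ch(E^*)=r-\sum_{j=1}^nb_j\sum_{l=1}^r\varepsilon(w_l)^j\,.$$
Together with \eqref{E:theta}, this gives
\begin{equation}\label{E:integral}
\sum_sr_s\,\chi([\mc V_{s,\tau}][E^*])=\int_{Z_\tau}\Big(r-\sum_{j=1}^nb_j\sum_{l=1}^r\varepsilon(w_l)^j\Big)\prod_{i=1}^n\frac{t_i}{\varepsilon(t_i)}\,.
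\end{equation}
This integral does not change if we replace $\varepsilon(T)$ by $\varepsilon(b_1T)$.
Indeed, this amounts to multiplying all Chern roots by $b_1$, which multiplies the integral by $b_1^n$, and then dividing the integrand by $b_1^n$.
Hence we may evaluate \eqref{E:integral} by applying $\delta$ to the formulae in Theorem~\ref{T:top}~$(c)$.
We obtain that
$$\sum_sr_s\,\chi([\mc V_{s,\tau}][E^*])=r\,\delta([Z])-\sum_{j=1}^nb_j\,\delta(s_j(E))\,.$$
Both sides lie in the torsion-free ring $R$, so the equality holds in $R$, and we may apply $\rho$ to it.
We have $\rho(b_j)=\beta_j\in\mfm$ by Lemma~\ref{L:fgl}~$(iii)$, and $\rho(\delta(s_j(E)))=\gamma(s_j(E))\in A$.
Therefore
$$\sum_s\rho(r_s)\,\chi([\mc V_{s,\tau}][E^*])\,\in\, r\,\gamma([Z])+\mfm\,.$$
Applying $\ell$ yields that $\chi([\mc V_\tau][E^*])\equiv r\bmod p$.
On the other hand, $\chi([\mc O_z][E^*])=r$.
As $E$ was arbitrary, the pairing of $[\mc V_\tau]-[\mc O_z]$ with any element of $\mathsf K(Z_\tau)$ is divisible by $p$.
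The statement follows by Theorem~\ref{T:top}~$(b)$.
\end{proof}

Let $L/F$ be a finite field extension and $Z$ a geometrically connected smooth projective $L$-variety.
The \emph{Weil restriction} $W=\mathsf R_{L/F}(Z)$ is a geometrically connected smooth projective $F$-variety, and $W(E)=Z(L\otimes_FE)$ for every field extension $E/F$.
For Weil restrictions of twisted flag varieties, the index of a Brauer class over $F(W)$ can be computed by index reduction formulae; see \cite{SvdB92} and \cite{MPW96}.
The following lower bound requires no knowledge of the $K$-theory of $Z$.
The first step of its proof is a standard use of twisted sheaves, as in \cite{KL08}.

\begin{thm}\label{T:index}
Let $k\in\nat$ and let $L/F$ be a finite field extension of degree divisible by $p^k$.
Let $Z$ be a geometrically connected smooth projective $L$-variety of unit genus and $W=\mathsf R_{L/F}(Z)$.
Let $\alpha\in\Br(F)$ and $j\leq k+1$.
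If $p^j$ divides $\ind\alpha$, then $p^j$ divides $\ind\alpha_{F(W)}$.
\end{thm}
\begin{proof}
We view $F$ as a subfield of $\cc$. Let $\Sigma$ be the set of $F$-embeddings $L\to\cc$.
Then $|\Sigma|=[L:F]$ and $W_\cc=\prod_{\tau\in\Sigma}Z_\tau$.
Let $\pi_\tau:W_\cc\to Z_\tau$ denote the projections.

Let $D$ be the central $F$-division algebra representing $\alpha$.
Set $m=\ind\alpha$ and $m'=\ind\alpha_{F(W)}$.
A minimal left ideal of $D\otimes_FF(W)$ has dimension $mm'$ over $F(W)$.
Its intersection with $D\otimes_F\mc O_W$ is a coherent sheaf $\mc M$ on $W$ of generic rank $mm'$ on which $D$ acts.
Since $D\otimes_F\cc$ is the algebra of $m\times m$ matrices, we have $\mc M_\cc\simeq\mc E^{\oplus m}$ for a coherent sheaf $\mc E$ on $W_\cc$ of generic rank $m'$.
For any vector bundle $\mc N$ on $W$, the cohomology groups of $\mc M\otimes\mc N$ are $D$-vector spaces, so their dimensions over $F$ are divisible by $m^2$.
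Hence $m$ divides $\chi(\mc E\otimes\mc N_\cc)$.

Let $\mc V$ be a vector bundle on $Z$ as in Proposition~\ref{P:bundle}.
By Galois descent, there is a vector bundle $\mc N$ on $W$ with $\mc N_\cc\simeq\bigotimes_{\tau\in\Sigma}\pi_\tau^*\mc V_\tau$.
The statement will follow once we have shown that
\begin{equation}\label{E:congruence}
\chi(\mc E\otimes\mc N_\cc)\equiv m'\bmod p^{k+1}\,.
\end{equation}

For $\tau\in\Sigma$, we choose a closed point $z_\tau$ of $Z_\tau$ and set $o_\tau=[\mc O_{z_\tau}]$ and $y_\tau=[\mc V_\tau]-o_\tau$.
For a subset $I\subseteq\Sigma$, we consider the integer
$$c_I=\chi\Big([\mc E]\cdot\prod_{\tau\in I}\pi_\tau^*y_\tau\cdot\prod_{\tau\in\Sigma\setminus I}\pi_\tau^*o_\tau\Big)\,.$$
It does not depend on the choice of the points, because the varieties $Z_\tau$ are connected.
Expanding the product $\prod_{\tau}\pi_\tau^*(o_\tau+y_\tau)$ gives
$$\chi(\mc E\otimes\mc N_\cc)=\sum_{I\subseteq\Sigma}c_I\,.$$
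We have $c_\emptyset=m'$.
Since $y_\tau\in p\,\mathsf K(Z_\tau)$ for all $\tau$, Theorem~\ref{T:top}~$(a)$ shows that $p^{|I|}$ divides $c_I$.

The group $G=\Aut(\cc/F)$ acts transitively on $\Sigma$.
We claim that $c_{\sigma I}=c_I$ for $\sigma\in G$ and $I\subseteq\Sigma$.
The integer $mc_I$ is given by the above formula with $\mc M_\cc$ in place of $\mc E$, and it can be computed in the algebraic Grothendieck ring of $W_\cc$.
Now $\sigma$ induces an automorphism of the scheme $W_\cc$ which preserves Euler characteristics of coherent sheaves.
Pulling back along it fixes $\mc M_\cc$ up to isomorphism, takes $\pi_\tau^*\mc V_\tau$ to $\pi_{\sigma\tau}^*\mc V_{\sigma\tau}$, and takes $\pi_\tau^*\mc O_{z_\tau}$ to $\pi_{\sigma\tau}^*\mc O_{z}$ for some closed point $z$ of $Z_{\sigma\tau}$.
This proves the claim.

Consider a nonempty subset $I\subseteq\Sigma$ and its $G$-orbit $\mc B$.
By transitivity, all elements of $\Sigma$ belong to the same number of members of $\mc B$.
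Hence $|\mc B|\cdot|I|$ is a multiple of $|\Sigma|$, and thus of $p^k$.
Let $p^v$ be the largest power of $p$ dividing $|I|$. Then $|I|\geq v+1$.
So $p^{k+1}$ divides $|\mc B|\cdot p^{|I|}$, and consequently it divides $\sum_{J\in\mc B}c_J=|\mc B|\cdot c_I$.
Summing over all orbits of nonempty subsets, we obtain \eqref{E:congruence}.
\end{proof}

\section{Examples of fields with a finite $C_2$-extension}\label{S:examples}

We now insert the function fields from Theorem~\ref{T:index} into a Merkurjev tower.

\begin{thm}\label{T:tower}
Let $F_0$ be a countable field of characteristic $0$, $k\in\nat$, and $L_0/F_0$ a field extension of degree $p^k$.
There exists a countable field extension $F/F_0$ with the following properties:
\begin{enumerate}[$(i)$]
\item $L_0\otimes_{F_0}F$ is a $C_2$-field.
\item For all $\alpha\in\Br(F_0)$ and $j\leq k+1$, if $p^j$ divides $\ind\alpha$, then $p^j$ divides $\ind\alpha_F$.
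\end{enumerate}
\end{thm}
\begin{proof}
For a field extension $E/F_0$, we set $L_E=L_0\otimes_{F_0}E$.
Let $\mc C$ be the class of countable extensions $E/F_0$ such that $L_E$ is a field and $(ii)$ holds with $E$ in place of $F$.
It contains $F_0$ and is closed under countable directed unions.
It is also closed under finite extensions of degree prime to $p$, since these are linearly disjoint from extensions of degree $p^k$ and preserve the $p$-part of the index.
Taking the fixed field of a Sylow pro-$p$ subgroup of the absolute Galois group, we see that every member of $\mc C$ is contained in a $p$-special member of $\mc C$.

Let $E\in\mc C$ and let $f$ be a form of degree $d\geq 1$ over $L_E$ in more than $d^2$ variables.
We claim that $f$ has a nontrivial zero over $L_{E'}$ for some $E'\in\mc C$ containing $E$.
We may assume that $E$ is $p$-special, and then so is $L_E$.
Let $Z$ be the $L_E$-variety given by Proposition~\ref{P:hypersurface} for $f$.
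Set $W=\mathsf R_{L_E/E}(Z)$ and $E'=E(W)$.
Since $W$ is geometrically integral, $L_{E'}$ is a field.
By Theorem~\ref{T:index}, it follows that $E'\in\mc C$.
The generic point of $W$ is an element of $W(E')=Z(L_{E'})$, and it yields a nontrivial zero of $f$ over $L_{E'}$.
This proves the claim.

For $E\in\mc C$, there are only countably many such forms $f$ over $L_E$.
Applying the claim to them one after the other and taking the union, we obtain a field $E^+\in\mc C$ containing $E$ such that all of them have a nontrivial zero over $L_{E^+}$.
We set $F_{n+1}=F_n^+$ for $n\in\nat$ and $F=\bigcup_{n\in\nat}F_n$.
Then $F\in\mc C$, which gives $(ii)$.
Every form over $L_F$ is defined over $L_{F_n}$ for some $n$, so $(i)$ holds as well.
\end{proof}

As in \cite[Proposition 4.3]{BB23}, classes of higher exponent are controlled through the indices of their multiples.

\begin{cor}\label{C:multiples}
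In the situation of Theorem~\ref{T:tower}, let $e\geq 1$ and let $\alpha\in\Br(F_0)$ be such that $\exp\alpha=p^e$ and $\ind p^{e-1}\alpha\geq p^{k+1}$.
Then $\exp\alpha_F=p^e$ and $\ind p^i\alpha_F\geq p^{k+e-i}$ for $0\leq i\leq e-1$.
\end{cor}
\begin{proof}
By property $(ii)$, we have $\ind p^{e-1}\alpha_F\geq p^{k+1}$. In particular $\exp\alpha_F=p^e$.
Every nonzero $p$-primary class $\beta\in\Br(F)$ satisfies $\ind\beta\geq p\cdot\ind p\beta$, by \cite[Lemma 5.7]{Alb39}.
The statement follows by descending induction on $i$.
\end{proof}

\begin{thm}\label{T:period-index}
Let $k\in\nat$.
There exist a field $F$ containing an algebraic closure of $\qq$ and a cyclic extension $L/F$ of degree $p^k$ such that the following hold:
\begin{enumerate}[$(a)$]
\item $L$ is a $C_2$-field.
\item Some tensor product of $k+1$ symbol algebras of degree $p$ over $F$ is a division algebra.
\item For every $e\geq1$, there exists a class in $\Br(F)$ of exponent $p^e$ and of index at least $p^{k+e}$.
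\end{enumerate}
\end{thm}
\begin{proof}
Let $F_0=\overline{\qq}(t,x_0,y_0,\dots,x_k,y_k)$ be a rational function field, and let $L_0$ be obtained by adjoining a $p^k$-th root of $t$.
We choose primitive $p^e$-th roots of unity $\zeta_e$ for $e\geq 1$ such that $\zeta_{e+1}^p=\zeta_e$.
Let $\alpha_e\in\Br(F_0)$ be the class of the tensor product of the symbol algebras $(x_j,y_j)_{\zeta_e}$ of degree $p^e$ for $0\leq j\leq k$.
Then $p^{e-1}\alpha_e=\alpha_1$.
As the $x_j$ and $y_j$ are independent variables, we have $\ind\alpha_1=p^{k+1}$, and hence $\exp\alpha_e=p^e$.
We take $F$ as in Theorem~\ref{T:tower} and $L=L_0\otimes_{F_0}F$.
Then $(a)$ and $(b)$ hold by that theorem, and $(c)$ holds by Corollary~\ref{C:multiples}.
\end{proof}

\begin{rem}
Let $p\in\{2,3\}$ and let $L/F$ be an extension of degree $p^k$ such that $L$ is a $C_2$-field.
By Theorem~\ref{T:Artin}, every $\alpha\in\Br(F)$ of exponent $p^e$ satisfies $\ind\alpha\leq[L:F]\cdot\ind\alpha_L\leq p^{k+e}$.
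So for these primes, the index in Theorem~\ref{T:period-index}~$(c)$ is the largest possible one for each $e$, and the range $j\leq k+1$ in Theorem~\ref{T:tower} cannot be enlarged.
\end{rem}

We can now answer Question~\ref{Q:su}.

\begin{thm}\label{T:su}
For every $k\geq 1$, there exist a nonreal field $F$ of characteristic $0$ and a cyclic extension $L/F$ of degree $2^k$ such that $L$ is a $C_2$-field and
$$u(L)=\su(L)=4\qquad\text{and}\qquad \su(F)\geq u(F)\geq 2k+4\,.$$
\end{thm}
\begin{proof}
We take $L/F$ as in Theorem~\ref{T:period-index} for $p=2$.
There are $F$-quaternion algebras $Q_0,\dots,Q_k$ whose tensor product is a division algebra.
Let $\alpha\in\Br(F)$ be its class, so that $\ind\alpha=2^{k+1}$.

Let $q$ be the anisotropic part of the orthogonal sum of the norm forms of $Q_0,\dots,Q_k$.
Then $q$ has even dimension, trivial discriminant and Clifford invariant $\alpha\neq 0$.
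Write $\dim q=2m+2$.
The Clifford algebra of $q$ is Brauer equivalent to a tensor product of $m$ quaternion algebras; see \cite[Section 38]{EKM08}.
Hence $m\geq k+1$, and therefore $u(F)\geq 2k+4$.

Since $\ind\alpha>[L:F]$, we have $\alpha_L\neq0$.
So one of $Q_0,\dots,Q_k$ is not split over $L$, and its norm form shows that $u(L)\geq4$.
On the other hand, $\su(L)\leq 4$ by Theorem~\ref{T:TLN}.
\end{proof}

We turn to Question~\ref{Q:Ci}.

\begin{cor}\label{C:Ci}
Let $i\geq 2$.
\begin{enumerate}[$(a)$]
\item There exists a quadratic extension $L/F$ of nonreal fields such that $L$ is a $C_i$-field and $u(F)\geq 3\cdot2^{i-1}$. In particular, $F$ is not a $C_i$-field.
\item For every prime $p$, there exists a cyclic extension $L/F$ of nonreal fields whose degree is a power of $p$ such that $L$ is a $C_2$-field while $F$ is not a $C_i$-field.
\end{enumerate}
\end{cor}
\begin{proof}
$(a)$ For $i=2$, this is Theorem~\ref{T:su} with $k=1$.
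If $L/F$ is an example for $i$, then $L(\!(X)\!)/F(\!(X)\!)$ is one for $i+1$.
Indeed, $L(\!(X)\!)$ is a $C_{i+1}$-field by \cite{Gre66}, and $u(F(\!(X)\!))=2u(F)$ by Springer's theorem.

$(b)$ By a theorem of Matzri \cite{Mat16}, over a $C_i$-field containing a primitive $p$-th root of unity, every Brauer class of exponent $p$ is represented by a tensor product of at most $p^{i-1}-1$ symbol algebras of degree $p$.
Hence it suffices to apply Theorem~\ref{T:period-index} with $k=p^{i-1}-1$.
\end{proof}

The quadratic extension can be chosen to be the one which occurs in Lang's conjecture.

\begin{ex}
Let $F_0=\qq(\sqrt{-2})(x_0,y_0,x_1,y_1)$. This field is nonreal and does not contain $\sqrt{-1}$.
We apply Theorem~\ref{T:tower} with $p=2$ and $L_0=F_0(\sqrt{-1})$.
We obtain a nonreal field $F$ such that $F(\sqrt{-1})$ is a $C_2$-field, while $(x_0,y_0)_F\otimes_F(x_1,y_1)_F$ is a division algebra.
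As in the proof of Theorem~\ref{T:su}, it follows that $u(F)\geq6$.
In contrast, by \cite{Ben19}, a nonreal function field $E$ of a real algebraic surface satisfies $u(E)=4$, and index and exponent agree in $\Br(E)$.
Neither of these two properties is therefore a consequence of the fact that $E(\sqrt{-1})$ is a $C_2$-field.
\end{ex}

We have not determined the exact value of $\su(F)$ in Theorem~\ref{T:su}.
Also, if a nonreal field has a finite extension which is a $C_1$-field, then its Brauer group is trivial, so our obstruction disappears.
The following case of Question~\ref{Q: Ci} remains.

\begin{qu}
Is every nonreal field which has a finite $C_1$-extension itself a $C_1$-field?
\end{qu}

\end{document}
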